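# Necklaces and the root multiplicities of indefinite Kac–Moody algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give exact, cancellation-free combinatorial formulas for all root multiplicities of a large class of indefinite Kac–Moody algebras. In every hyperbolic algebra of rank two, the multiplicity of an imaginary root is the number of Lyndon words of that degree in which, cyclically, each run is at most an explicit constant times as long as the preceding run. In higher rank, multiplicities count aperiodic necklaces of Lakshmibai–Seshadri paths. The second formula covers the Feingold–Frenkel algebra $A_1^{++}$ at all levels, and every symmetrizable algebra whose Cartan matrix has no entry $-1$.

## 1. Introduction

Let $\mathfrak g$ be a symmetrizable Kac–Moody algebra with Cartan matrix $a_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$, $i,j\in I$. Write $W$ for the Weyl group, $Q\supset Q^+$ for the root lattice and its positive cone, $\omega_i$ for the fundamental weights, and $\rho=\sum\omega_i$. For $J\subset I$, let $W_J$ and $Q_J$ be the corresponding subgroup and sublattice.

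### 1.1 Previous work

Lalonde and Ram [LR] proposed studying the root multiplicities of Kac–Moody algebras through Lyndon words. Avdieiev–Tsymbaliuk [AT] and Elkins–Tsymbaliuk [ET] developed the theory of standard Lyndon words in affine type, where the multiplicities are classical. In indefinite type the best previous results are the following.

* The Berman–Moody formula [BM] is an alternating sum, and Peterson's formula is a recursion. See [CFL] for a survey.
* Lyndon words are known to count multiplicities in degrees where the only Serre relations that intervene are commutations [AKV].
* In symmetric rank two, Kang, Lee and Lee [KLL] express multiplicities as *signed* counts of Dyck paths.
* The multiplicity of an indivisible root counts stable components of quiver varieties (in symmetric type), or cuspidal KLR modules [BKT, TW]. From this, Tingley [T] in rank two and Chan–Tingley [CT] in rank three derived combinatorial *upper bounds*. These are not exact in general.
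* For $A_1^{++}$, explicit formulas have been worked out at low levels, beginning with [FF]. Legros [Le] recently proved Frenkel's upper bound for this algebra.

To my knowledge, no explicit cancellation-free rule for all root multiplicities was known for any indefinite Kac–Moody algebra. Theorems A and B give such rules.

### 1.2 Rank two

Let $a_{12}=-m_1$ and $a_{21}=-m_2$, with $m_1m_2>4$. Put
$$\kappa_i=\frac{m_i}{2}\left(1+\sqrt{1-\frac4{m_1m_2}}\right).$$
Read a word containing both letters $1,2$ around a circle. Call it **admissible** if every maximal run of the letter $i$ is at most $\kappa_i$ times as long as the run preceding it.

**Theorem A.** *If $\beta=n_1\alpha_1+n_2\alpha_2\in Q^+\setminus\{0\}$ is not a real root, then $\operatorname{mult}\beta$ is the number of admissible Lyndon words with $n_1$ letters $1$ and $n_2$ letters $2$.*

For example, let $m_1=m_2=3$, so that $\kappa_i=(3+\sqrt5)/2$. The Lyndon words of degree $4\alpha_1+3\alpha_2$ are
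$$1111222,\quad 1112122,\quad 1112212,\quad 1121122,\quad 1121212.$$
Only the third is inadmissible, because its run $111$ cyclically follows a single $2$. The multiplicity is therefore $4$.

For $m_1=m_2$, the ratio inequality appears in [T] as a necessary condition on Dyck paths. Theorem A shows that imposing it around a circle, in place of the Dyck condition, gives the exact answer.

### 1.3 Higher rank

Call a connected Dynkin diagram a **core–leg diagram** if $I=H\sqcup\bigsqcup_{i\in H}C_i$, where:

* the *core* $H$ has at least two nodes, and $a_{ij}\neq-1$ for all $i,j\in H$;
* each *leg* $C_i$ is a possibly empty path of simple edges, one end $i'$ of which is joined to $i$ by a simple edge;
* no other edge meets a leg.

Real roots have multiplicity one. Every positive imaginary root is $W$-conjugate to a root $\beta$ that has connected support and is *antidominant*, meaning $\langle\beta,\alpha_i^\vee\rangle\le0$ for all $i$ [K, Theorem 5.4]. Its multiplicity depends only on the subdiagram on its support, which is again a core–leg diagram. If that subdiagram is $A_1^{(1)}$, the multiplicity is one. So it suffices to treat antidominant $\beta$ of full support in a diagram other than $A_1^{(1)}$.

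We use two standard operations. The Demazure product is determined by $v*s_i=\max(v,vs_i)$. For dominant $\lambda$, let $B(\lambda)$ be the set of Lakshmibai–Seshadri paths of shape $\lambda$ [Li]. A path $\pi$ has an endpoint $\operatorname{wt}\pi\in\lambda-Q^+$ and directions $\sigma_1>\dots>\sigma_r$ in $W/W_\lambda$. If $vW_\lambda\ge\sigma_1$, put $u_0=v$, let $u_t$ be the Bruhat-largest element of $\sigma_t$ that is $\le u_{t-1}$, and set
$$v\downarrow\pi=u_r .$$
Otherwise $v\downarrow\pi$ is undefined. The maxima exist by Deodhar's lemma [LS, Proposition 3.1]. For $\lambda=0$ there is one path, and $v\downarrow\pi=v$.

The group $W_H$ is right-angled. Fix a node $o\in H$. A **block** is an element $y\ne s_o$ of $W_H$ all of whose reduced words begin with $o$ and contain $o$ exactly once. Blocks are pyramids of the kind used by Lalonde [La]. Fix one reduced word for each block.

Let $(y_1,\dots,y_M)$ be a sequence of blocks whose concatenated word $i_1\cdots i_N$ contains every letter of $H$. Extend the word periodically. Let $k^+$ be the next position after $k$ carrying the letter $i_k$, and put
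$$\lambda_k=\Big(-2-\sum_{k<l<k^+}a_{i_ki_l}\Big)\omega_{i_k}+\omega_{i_k'},$$
omitting the last term if $C_{i_k}$ is empty.

Each $\lambda_k$ is dominant, because a neighbour of $i_k$ occurs between positions $k$ and $k^+$. Indeed, a block is reduced, its second letter is a neighbour of $o$, and each letter after the first is preceded within the block by one of its neighbours.

Let $z_i=w_{C_i}s_i$, where $w_{C_i}$ is the longest element of $W_{C_i}$. A **circuit** is such a sequence of blocks together with paths $\pi_k\in B(\lambda_k)$ and elements $v_k\in W$ satisfying
$$v_k=(v_{k-1}*z_{i_k})\downarrow\pi_k\qquad(k\in\mathbb Z/N).$$
Its **degree** is $\sum_k(\alpha_{i_k}+\lambda_k-\operatorname{wt}\pi_k)$. Rotation moves the first block, with its decorations, to the end. An *aperiodic necklace* is a rotation class of sequences that are not proper powers. Once the alphabet is ordered, each such class contains exactly one Lyndon word.

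**Theorem B.** *Let $\mathfrak g$ have a core–leg diagram other than $A_1^{(1)}$, and let $\beta\in Q^+$ be antidominant with full support. Then $\operatorname{mult}\beta$ is the number of aperiodic necklaces of circuits of degree $\beta$.*

The Feingold–Frenkel algebra has core $\{1,2\}$ with $a_{12}=a_{21}=-2$, and one leg $C_1=\{0\}$. For $o=1$ the only block is $s_1s_2$, which gives the following.

**Corollary C.** *For an antidominant root $\beta$ of $A_1^{++}$ of positive level, $\operatorname{mult}\beta$ is the number of aperiodic necklaces of pairs $(\pi_k,v_k)\in B(\omega_0)\times W$ such that*
$$v_k=(v_{k-1}*s_2s_0s_1)\downarrow\pi_k,\qquad \sum_k(\alpha_1+\alpha_2+\omega_0-\operatorname{wt}\pi_k)=\beta .$$

For example, $2\alpha_0+4\alpha_1+3\alpha_2$ has multiplicity $5$. Write $[j\cdots k]$ for the path obtained from the highest path by the root operators $f_j\cdots f_k$. The five necklaces have path sequences
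$$([0112210]),\quad([0],[1210]),\quad([10],[210]),\quad([\,],[0],[10]),\quad([\,],[10],[0]).$$

**Scope.** These theorems compute dimensions and do not construct bases. The admissible words are equinumerous with the standard Lyndon words of [LR] in each imaginary degree, but I do not claim that they are the same words. Diagrams outside the stated classes, notably $E_{10}$, are not covered.

## 2. Counting necklaces

Let $R=\mathbb Q[[x_i:i\in I]]$ and write $x^\gamma=e^{-\gamma}$. The Weyl–Kac denominator identity [K, §10.4] is
$$\Delta:=\prod_{\alpha>0}(1-x^\alpha)^{\operatorname{mult}\alpha}=\sum_{v\in W}(-1)^{\ell(v)}x^{\rho-v\rho}.$$
The product form gives
$$[x^\beta](-\log\Delta)=\sum_{k\mid\beta}\frac{\operatorname{mult}(\beta/k)}{k}.\tag{1}$$

Consider a set of finite sequences that is closed under rotation and contains $z$ if and only if it contains $z^k$. Suppose it has a rotation-invariant degree with $\deg z^k=k\deg z$. Let $\nu(\gamma)$ count its aperiodic necklaces of degree $\gamma$. Each sequence is a power of a unique aperiodic one, and an aperiodic sequence $z$ has $|z|$ distinct rotations. Hence
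$$\sum_{\deg z=\beta}\frac1{|z|}=\sum_{k\mid\beta}\frac{\nu(\beta/k)}k.\tag{2}$$

## 3. Proof of Theorem A

In this section $\{i,j\}=\{1,2\}$. The numbers $\kappa_i$ are irrational, since $n(n-4)$ is not a square for $n>4$. They satisfy
$$\kappa_i+\kappa_j^{-1}=m_i,\qquad \kappa_1\kappa_2>1.\tag{3}$$

Call a linear word **steep** if every run after the first, of letter $i$ say, is more than $\kappa_i$ times as long as the preceding run. Let $\mathcal S_i$ consist of the empty word and the steep words ending in $i$. Let $E_i$ and $O_i$ be the generating functions of its members with an even and an odd number of runs, respectively. Put $P_i=E_i+O_i$.

**Lemma 1.** *The product of $1-x^{\deg\ell}$ over all admissible Lyndon words $\ell$ equals $E_1E_2-O_1O_2$.*

*Proof.* Work modulo terms of degree greater than an arbitrary $h$, with matrices indexed by runs of length at most $h$. Let $\mathsf J(r,r')=x^{\deg r'}$ if $r$ and $r'$ have different letters, and $0$ otherwise. Let $\mathsf N$ retain only the entries for which $rr'$ is steep.

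Then $\operatorname{tr}(\mathsf J-\mathsf N)^M$ enumerates admissible cyclic sequences of $M$ runs. By (2), the product in the lemma is $\det(1-\mathsf J+\mathsf N)$. The matrix $\mathsf N$ is nilpotent because $\kappa_1\kappa_2>1$.

Factor $\mathsf J=\mathsf{UV}$ through the two letters. Here $\mathsf U(r,i)=1$ if $r$ has letter $j$, $\mathsf V(i,r)=x^{\deg r}$ if $r$ has letter $i$, and all other entries vanish. Expanding $(1+\mathsf N)^{-1}$ as a geometric series gives
$$\det(1-\mathsf J+\mathsf N)=\det\big(1-\mathsf V(1+\mathsf N)^{-1}\mathsf U\big)=\det\begin{pmatrix}E_2&-O_1\\-O_2&E_1\end{pmatrix}.\qquad\square$$

Let $W$ act on monomials by $w(x^\gamma)=x^{w\gamma}$. The first identity below, and its proof by reflecting alternate parts, come from the lecture hall theory of Bousquet-Mélou and Eriksson [BE].

**Lemma 2.** $\displaystyle P_i=\frac{s_i(P_j)}{1-x_i}$ *and* $\displaystyle O_i=\frac{x_i\,s_i(E_j)}{1-x_i}$.

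*Proof.* Put $L(b)=\lceil\kappa_ib\rceil$ and $U(b)=\lfloor b/\kappa_j\rfloor$. By (3), $L(b)+U(b)=m_ib$.

The members of $\mathcal S_j$ are the words $i^{a_0}j^{b_1}i^{a_1}\cdots i^{a_{l-1}}j^{b_l}$ with $l\ge0$, $b_1,\dots,b_l\ge1$, and
$$L(b_t)\le a_t\le U(b_{t+1})\qquad(0\le t<l),$$
where $b_0=0$. The members of $\mathcal S_i$ are these words followed by $i^{a_l}$ with $a_l\ge L(b_l)$.

Given a member of $\mathcal S_j$ and an integer $n\ge0$, set
$$a_t'=L(b_t)+U(b_{t+1})-a_t\quad(t<l),\qquad a_l'=L(b_l)+n.$$
This defines a bijection $\mathcal S_j\times\mathbb Z_{\ge0}\to\mathcal S_i$. Since $\sum a'_t=m_i\sum b_t-\sum a_t+n$, it sends degree $\gamma$ to $s_i\gamma+n\alpha_i$. This proves the first identity.

Now repeat the construction with $L(b_0)$ redefined to be $1$. It matches pairs consisting of an even member of $\mathcal S_j$ and an integer $n\ge 0$ with the odd members of $\mathcal S_i$. It sends degree $\gamma$ to $s_i\gamma+(n+1)\alpha_i$. This proves the second identity. $\square$

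We now iterate Lemma 2. The degrees of $\mathcal S_i$ lie in the monoid
$$K_i=\{n_i\alpha_i+n_j\alpha_j\in Q^+: n_i\ge\kappa_in_j\}.$$
By (3), $s_i$ maps $K_j$ injectively into $K_i$, so it induces a homomorphism of the corresponding power series rings.

The linear form $\varphi_i=n_i-n_j/\kappa_j$ has a positive lower bound on $K_i\setminus\{0\}$, and $\varphi_i\circ s_i=\kappa_i\varphi_j$. Since $\kappa_1\kappa_2>1$, iterating these maps sends all nonzero degrees uniformly to infinity. The iterations below therefore converge.

Let $w_{i,k}=s_is_js_i\cdots$ have $k$ factors. Put $\gamma_{i,1}=\alpha_i$, $\gamma_{i,2}=s_i\alpha_j$, $\gamma_{i,3}=s_is_j\alpha_i$, and so on. The $\gamma_{i,k}$ list each positive real root once, and $\gamma_{i,1}+\dots+\gamma_{i,k}=\rho-w_{i,k}\rho$. The first identity of Lemma 2 gives
$$P_i=\prod_{k\ge1}(1-x^{\gamma_{i,k}})^{-1}.$$
Dividing the two identities shows that $G_i=O_i/P_i$ satisfies $G_i=x_i(1-s_iG_j)$. Hence
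$$G_i=\sum_{k\ge1}(-1)^{k-1}x^{\rho-w_{i,k}\rho},$$
so $1-G_1-G_2=\Delta$. Therefore
$$E_1E_2-O_1O_2=P_1P_2(1-G_1-G_2)=\prod_{\alpha>0\ \text{imaginary}}(1-x^\alpha)^{\operatorname{mult}\alpha}.$$
Comparing exponents with Lemma 1 proves Theorem A. $\blacksquare$

## 4. Proof of Theorem B

We first write $-\log\Delta$ as a sum of traces of products of Demazure operators, in the spirit of Ihara's zeta function. We then conjugate each product to one with a nonnegative matrix in the Schubert basis, and check that this does not change the relevant coefficient of the trace.

Fix $\beta$ as in the theorem and put $h=\operatorname{ht}\beta$. Write $f\equiv g$ if $f$ and $g$ have the same coefficient of $x^\beta$. Since $\beta$ is antidominant, $v^{-1}\beta-\beta\in Q^+$ for every $v\in W$. As $\beta$ has full support,
$$\beta\notin vQ_J\qquad\text{for all } v\in W,\ J\subsetneq I.\tag{4}$$

### 4.1 Demazure operators

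In the twisted group algebra of $W$ over rational functions in the $e^\mu$, put
$$D_i=(1-e^{-\alpha_i})^{-1}(1-e^{-\alpha_i}s_i),\qquad T_i=D_i-1 .$$
Both families satisfy the braid relations. We have $D_uD_v=D_{u*v}$, $T_i^2=-T_i$, and $D_v=\sum_{w\le v}T_w$. A direct calculation gives $T_i=e^{-\omega_i}D_ie^{\omega_i-\alpha_i}$.

For dominant $\lambda$ we use the Chevalley formula
$$D_ve^\lambda=\sum_\pi e^{\operatorname{wt}\pi}D_{v\downarrow\pi},\tag{5}$$
summed over the finitely many $\pi\in B(\lambda)$ for which $v\downarrow\pi$ is defined. It is due to Pittie–Ram [PR] in finite type and to Lenart–Shimozono in general.

In [LS, Theorem 3.2] it is stated as $T_we^\lambda=\sum e^{\operatorname{wt}\pi}T_z$, summed over pairs $(z,\pi)$ whose iterated minimal lift $\operatorname{up}(z,\pi)$ equals $w$. Summing over $w\le v$ gives (5). Indeed, $\operatorname{up}(z,\pi)\le v$ and $z\le v\downarrow\pi$ both say that there is a chain $v\ge u_1\ge\dots\ge u_r\ge z$ with $u_t\in\sigma_t$.

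Represent $\sum a_uu$ by the $W\times W$ matrix with $(v,v')$ entry $v(a_{v^{-1}v'})$. This representation is multiplicative. The matrix $D_i$ has entries in $R$ and is block diagonal. For $v<vs_i$ and $\gamma=v\alpha_i$, its block on $(v,vs_i)$ is
$$\frac1{1-x^\gamma}\begin{pmatrix}1&-x^\gamma\\1&-x^\gamma\end{pmatrix}.\tag{6}$$

The element $e^\mu$ is represented by the scalar $e^\mu$ times $L_\mu=\operatorname{diag}(x^{\mu-v\mu})$. The matrix $L_\mu$ depends only on the numbers $\langle\mu,\alpha_j^\vee\rangle$, and $L_{\omega_j}$ commutes with $D_i$ for $i\ne j$. In matrix form,
$$T_i=x^{\alpha_i}\,L_{\omega_i}^{-1}D_iL_{\omega_i}^{-1}\prod_{j\ne i}L_{\omega_j}^{-a_{ji}}.\tag{7}$$

### 4.2 A finite module

Let $\bar R$ be $R$ modulo terms of degree greater than $h$. Choose $h'\ge h$. Let $\Omega$ be the finite set of $v\in W$ such that every positive root $\gamma$ with $v^{-1}\gamma<0$ has height at most $h'$. These sets exhaust $W$ as $h'$ grows.

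If $v\in\Omega$ and $vs_i\notin\Omega$, then $v\alpha_i$ is positive of height greater than $h$, so $D_i(v,vs_i)=0$ in $\bar R$. Thus the $\Omega\times\Omega$ submatrices multiply as the full matrices do. They act on $V=\bar R^\Omega$. All traces below are taken on $V$, over $\bar R$.

**Lemma 3.** *Let $J\subsetneq I$, let $Z$ be a rational linear combination of products of the $D_j$ with $j\in J$, and let $X$ be a diagonal rational matrix. Then $\operatorname{tr}(XZ)\equiv0$.*

*Proof.* By (6), $Z(v,v)$ involves only monomials $x^\gamma$ with $\gamma\in vQ_J$. Apply (4). $\square$

Order the $\mathbb Q$-basis $x^\gamma\delta_v$ of $V$ first by $\operatorname{ht}\gamma$ and then by $\ell(v)$. By (6), all the $D_i$ are triangular. So the composition factors of $V$ are characters $\chi_v$, where $\chi_v(T_i)=-1$ if $i$ is a descent of $v$ (that is, $vs_i<v$) and $\chi_v(T_i)=0$ otherwise.

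The descents of $v$ generate a finite group. Hence $T_w$ is strictly triangular unless $w$ lies in a finite standard parabolic subgroup. Cutting a reduced word into long pieces shows that $T_w=0$ on $V$ for all sufficiently long $w$. We may therefore define
$$\Pi_K=\sum_{w\in W_K}T_w\quad(K\subset I),\qquad \Pi=\Pi_I .$$
Pairing $w$ with $s_jw$, or with $ws_j$, gives $D_j\Pi_K=\Pi_KD_j=\Pi_K$ for $j\in K$. So $\Pi_K$ is idempotent. A row or column vector is fixed by $\Pi_K$ exactly when it is fixed by all $D_j$ with $j\in K$.

Let $\partial=\sum x_i\,\partial/\partial x_i$ and $X=\operatorname{diag}(\operatorname{ht}(\rho-v\rho))$.

**Lemma 4.** *We have $\operatorname{tr}(X\Pi)=\partial\log\Delta$ and $\partial\Pi_K=\Pi_KX(1-\Pi_K)$.*

*Proof.* By (6), the column vectors fixed by all $D_i$ are the constant ones. The row vector $\eta(v)=(-1)^{\ell(v)}x^{\rho-v\rho}$ is fixed by all $D_i$, and it vanishes in $\bar R$ outside $\Omega$. Hence $\Pi(u,v)=\eta(v)/\Delta$. Since $\partial\eta=\eta X$, the first identity follows.

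The nonzero entries of $D_j$ are $D_j(v,u)=\eta(u)/(\eta(v)+\eta(vs_j))$. Differentiating gives $\partial D_j=D_jX(1-D_j)$.

For $j\in K$, differentiating $D_j\Pi_K=\Pi_K$ now gives $D_j\,\partial\Pi_K=\partial\Pi_K$. Hence $\Pi_K\,\partial\Pi_K=\partial\Pi_K$, and idempotence gives $(\partial\Pi_K)\Pi_K=0$.

Differentiating $\Pi_KD_j=\Pi_K$ gives $(\partial\Pi_K-\Pi_KX)(1-D_j)=0$. Therefore
$$\partial\Pi_K-\Pi_KX=(\partial\Pi_K-\Pi_KX)\Pi_K=-\Pi_KX\Pi_K.\qquad\square$$

### 4.3 The denominator as a sum of traces

Let $C$ be the union of the legs. Let $H'$ be the set of core nodes that are neither equal nor adjacent to $o$. Put
$$r=\Pi_{C\cup H'},\qquad p=\Pi_{I\setminus\{o\}}-r,\qquad q=\Pi_{C\cup H'\cup\{o\}}-r .$$
Then $rp=pr=p$ and $p^2=-p$, and likewise for $q$.

**Proposition 5.** $\displaystyle-\log\Delta\equiv\sum_{M\ge1}\frac1M\operatorname{tr}\big((qp)^M\big)$.

*Proof.* If $\chi_v(q)\neq0$, then $o$ is a descent of $v$. If $\chi_v(p)\ne0$, then some core neighbour of $o$ is a descent of $v$. Adjacent core nodes generate an infinite group, so these cannot both happen. Thus $qp$ is nilpotent.

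Let $\Sigma=r+p+q+pq+qp+\cdots$ be $r$ plus the sum of all alternating products. Then $p\Sigma=q\Sigma=0$ and $r\Sigma=\Sigma$. So every $D_j$ fixes $\Sigma$ on the left, and $\Pi\Sigma=\Sigma$. On the other hand, $\Pi p=\Pi q=0$ gives $\Pi\Sigma=\Pi$. Hence $\Sigma=\Pi$.

By Lemma 4, $r(\partial p)r=-(r+p)Xp$, and likewise for $q$. Therefore
$$\frac1M\,\partial\operatorname{tr}\big((qp)^M\big)=-\operatorname{tr}\big(X(pq)^M(r+p)\big)-\operatorname{tr}\big(X(qp)^M(r+q)\big).$$
When we sum over $M$, each alternating product of length at least two occurs exactly once. By Lemmas 3 and 4, the sum is
$$-\operatorname{tr}\big(X(\Pi-r-p-q)\big)\equiv-\partial\log\Delta .$$
Finally, $\partial$ multiplies the coefficient of $x^\beta$ by $h\neq0$. $\square$

For $i\in H$, put $c_i=\Pi_{C_i}=D_{w_{C_i}}$ and $c=\prod_ic_i$. The symmetric group $W_{C_i\cup\{i\}}$ has two double cosets under $W_{C_i}$, so
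$$b_i:=c_iT_ic_i=\Pi_{C_i\cup\{i\}}-c_i .$$
The $b_i$ commute with all the $c_j$ and satisfy $b_i^2=-b_i$. Also $b_ib_j=b_jb_i$ when $a_{ij}=0$. So $b_y$ is well defined for $y\in W_H$, as the product along a reduced word. It vanishes for long $y$, since $\chi_v(b_i)\ne0$ forces $i$ to be a descent of $v$. Let
$$Y=\sum_{y\text{ a block}}b_y .$$

**Lemma 6.** $\operatorname{tr}\big((qp)^M\big)\equiv\operatorname{tr}(cY^M)$.

*Proof.* For $K\subset H$ we have $\Pi_{C\cup K}=c\sum_{u\in W_K}b_u$. Indeed, the right side is killed on the left by each $b_i$ with $i\in K$, so it is fixed by $\Pi_{C\cup K}$. Multiplying it by $\Pi_{C\cup K}$ also gives $\Pi_{C\cup K}$, because $\Pi_{C\cup K}b_i=0$.

It follows that $q=rb_o=b_or$ and $p=r\sum_ub_u$. Here $u$ runs over the nontrivial elements of $W_{H\setminus\{o\}}$ with no left descent in $H'$. The elements $s_ou$ are precisely the blocks, so $qp=rY$. Since $qpr=qp$, we obtain $(qp)^M=rY^M$.

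Let $j\in H'$. The map $y\mapsto ys_j$ is an involution on the blocks that contain a neighbour of $j$, and $(b_y+b_{ys_j})b_j=0$. Hence
$$Yb_j=b_jY_j,\tag{8}$$
where $Y_j$ is the sum of $b_y$ over the blocks containing no neighbour of $j$. In particular $Z=cY^M$ preserves $b_jV$.

For a set $K\subset H'$ of pairwise nonadjacent nodes, $\varepsilon_K=\prod_{j\in K}(-b_j)$ is an idempotent with image $\bigcap_{j\in K}b_jV$. The element $r_0=\sum_{u\in W_{H'}}b_u$ is an idempotent that kills each $b_j$ with $j\in H'$. Consider the complex
$$\cdots\to\bigoplus_{|K|=2}\varepsilon_KV\to\bigoplus_{|K|=1}\varepsilon_KV\to V\xrightarrow{\,r_0\,}r_0V\to0,$$
whose other maps are alternating sums of inclusions.

Each term is an exact functor of $V$, so exactness can be checked on the composition factors $\chi_v$. There the complex is either the augmented chain complex of a nonempty simplex or an isomorphism $\mathbb Q\to\mathbb Q$. Thus it is exact.

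Its terms are direct summands of free modules over the local ring $\bar R$, hence free, and $Z$ acts on it. Therefore
$$\operatorname{tr}(rY^M)=\operatorname{tr}(r_0Z)=\sum_K(-1)^{|K|}\operatorname{tr}(Z\varepsilon_K).$$
If $j\in K$, then (8) expresses $Z\varepsilon_K$ without using any core neighbour of $j$. By Lemma 3, only $K=\varnothing$ contributes. $\square$

By Lemma 3 again, words that omit a letter of $H$ contribute nothing. In the remaining words the factor $c$ is absorbed. So
$$-\log\Delta\equiv\sum_{M\ge1}\frac1M\sum_{(y_1,\dots,y_M)}\operatorname{tr}(b_{i_1}\cdots b_{i_N}),\tag{9}$$
where the inner sum is over the sequences of blocks allowed in a circuit.

### 4.4 Removing the signs

Fix one such sequence and put $\beta_0=\sum_k\alpha_{i_k}$. In its trace, move the right-hand factor $c_{i_k}$ of each $b_{i_k}$ cyclically to the right until it is absorbed at position $k^+$. This gives $\operatorname{tr}\prod_k(c_{i_k}T_{i_k})$.

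Now substitute (7) into the product of full matrices. For each $k$, collect all powers of $L_{\omega_{i_k}}$ lying between positions $k$ and $k^+$ immediately after the factor $D_{i_k}$ at position $k$. Their total exponent is $-2-\sum_{k<l<k^+}a_{i_ki_l}$.

Moving a diagonal factor from one end of the product to the other does not change diagonal entries. Therefore
$$\operatorname{tr}(b_{i_1}\cdots b_{i_N})=x^{\beta_0}\sum_{v\in\Omega}F(v,v),\qquad F=\prod_{k=1}^ND_{z_{i_k}}L_{\lambda_k}.\tag{10}$$
The $\lambda_k$ are dominant, so $F$ has entries in $R$. In particular, only the finitely many words with $N\le h$ contribute to (9), whatever the choice of $h'$.

**Proposition 7.** *For all sufficiently large $h'$, the coefficient of $x^\beta$ in (10) is the number of circuits of degree $\beta$ on the given sequence of blocks.*

*Proof.* Write $\hat Z=L_\rho ZL_\rho^{-1}$. The block (6) becomes
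$$\frac1{1-x^\gamma}\begin{pmatrix}1&-1\\x^\gamma&-x^\gamma\end{pmatrix}.\tag{11}$$
Let $\Theta(v,u)=\hat D_v(1,u)$, where $1$ is the identity of $W$. This matrix has entries in $R$, vanishes unless $u\le v$, and has units on its diagonal. So $\Theta^{-1}$ exists and has the same properties.

By $D_vD_z=D_{v*z}$ and (5), the rows $\Theta_v$ satisfy
$$\Theta_v\hat D_z=\Theta_{v*z},\qquad\Theta_vL_\lambda=\sum_\pi x^{\lambda-\operatorname{wt}\pi}\,\Theta_{v\downarrow\pi}.$$
Consequently the generating function of the circuits with $v_0=v$ is the $(v,v)$ entry of $x^{\beta_0}\Theta\hat F\Theta^{-1}$. This entry is
$$\sum_{u\le v\le u'}x^{\beta_0}\,\Theta(v,u)\,\hat F(u,u')\,\Theta^{-1}(u',v).\tag{12}$$

**Claim.** For all but finitely many $u$, every summand in (12) is $\equiv0$, for all $v$ and $u'$.

Each $u$ admits only finitely many $u'$ and $v$ with a nonzero summand. Given the claim, we may therefore sum the coefficients of $x^\beta$ in any order. Summing over $v$ first leaves $x^{\beta_0}\sum_u\hat F(u,u)$. Since $\hat F(u,u)=F(u,u)$, the proposition follows.

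*Proof of the claim.* Expand $\hat F(u,u')$ as a sum over walks from $u$ to $u'$. Each simple factor $\hat D_j$ either leaves the current element $w$ fixed or moves it to $ws_j$. Call a walk *relevant* if its weight is nonzero in $\bar R$.

Put $d_j(w)=\operatorname{ht}(\omega_j-w\omega_j)\ge0$. A move from $w$ to $ws_j$ changes $d_j$ by $\operatorname{ht}(w\alpha_j)$ and leaves the other $d_l$ unchanged. By (11), a move that lowers $d_j$ by $a$ contributes a factor of degree at least $a$. If $\omega_j$ occurs in $\lambda_k$, then $L_{\lambda_k}$ contributes degree at least the current value of $d_j$. Hence:

> $(*)$ If $\omega_j$ occurs in $\lambda_k$, then along a relevant walk $d_j\le h$ at all times up to the factor $L_{\lambda_k}$.

Let $J$ be the set of $j$ such that $\omega_j$ occurs in no $\lambda_k$. The weight $\sum_{j\notin J}\omega_j$ has stabilizer $W_J$. By $(*)$, the starting points of relevant walks therefore lie in finitely many cosets $uW_J$. If $W_J$ is finite, the claim follows.

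Put $\lambda=\sum_k\lambda_k$. By construction, $\lambda+\beta_0$ pairs to zero with every simple coroot. Thus $J$ consists of the leg nodes other than the nodes $i'$, together with the core nodes $j$ for which $\langle\beta_0,\alpha_j^\vee\rangle=0$. So $W_J$ is finite unless $J$ contains adjacent core nodes $i,j$.

Suppose it does, and write $\beta_0=\sum_{l\in H}t_l\alpha_l$, where all $t_l>0$. Then
$$2t_i=\sum_{l\in H\setminus\{i\}}|a_{il}|t_l\ge2t_j,$$
and symmetrically with $i$ and $j$ exchanged. This forces $H=\{i,j\}$ and $a_{ij}=a_{ji}=-2$. So $H\subset J$. Also $J\ne I$, because the diagram is not $A_1^{(1)}$ and so has a nonempty leg.

In this remaining case, let $l\notin J$. Then $l$ is the first node of a leg. The weight $-\alpha_l$ is dominant for $J$, so its stabilizer in $W_J$ is generated by the simple reflections that fix it. These omit one of the two core nodes, so the stabilizer is finite. Each coset of $W_J$ therefore contains only finitely many $w$ with $|\operatorname{ht}(w\alpha_l)|\le h$.

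Every factor $\hat D_l$ is followed by some $L_{\lambda_k}$ containing $\omega_l$. By $(*)$, a relevant walk can move from $w$ to $ws_l$ only if $|\operatorname{ht}(w\alpha_l)|\le h$. The walks have bounded length. So for all but finitely many $u$, a relevant walk from $u$ stays in $uW_J$, and its factors $\hat D_l$ with $l\notin J$ contribute $1$ in $\bar R$.

For such $u$, the diagonal factors together with $x^{\beta_0}$ contribute
$$x^{\beta_0+\lambda-u\lambda}=x^{u\beta_0},$$
and $\beta_0\in Q_J$. Hence, in $\bar R$, the series $x^{\beta_0}\hat F(u,u')$ vanishes unless $u'\in uW_J$, and it involves only exponents in $uQ_J$.

The product $\Theta(v,u)\Theta^{-1}(u',v)$ also involves only such exponents. Indeed, cosets are convex in the Bruhat order. So $v\in uW_J$, and the block of $\Theta^{-1}$ on this coset is the inverse of the block of $\Theta$. If $g$ is the minimal element of the coset, that block is
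$$\Theta(gw,gw')=\Theta(g,g)\,\hat D_w(g,gw')\qquad(w,w'\in W_J).$$
The scalar $\Theta(g,g)$ cancels in the product, and the entries $\hat D_w(g,gw')$ involve only exponents in $uQ_J$. The claim now follows from (4). $\square$

Choose $h'$ large enough for all words with $N\le h$. Circuits with $N>h$ have degree of height greater than $h$. So (9) and Proposition 7 give
$$[x^\beta](-\log\Delta)=\sum_{M\ge1}\frac1M\,\#\{\text{circuits of degree }\beta\text{ with }M\text{ blocks}\}.$$
Every $\beta/k$ lying in $Q$ is again antidominant with full support. Comparing (1) with (2) and inducting on the height proves Theorem B. $\blacksquare$
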